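# Tame topology of non-archimedean analytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Berkovich analytic space is locally contractible, and that every compact one has the homotopy type of a finite simplicial complex. There is no assumption on the singularities or the ground field, and no algebraicity assumption. The main step is that a strictly affinoid space admits a strong deformation retraction onto a finite polyhedron, preserving the absolute values of finitely many prescribed functions.

## 1. Introduction

Let $k$ be a complete non-archimedean field. Analytic spaces are those of [Be93], and "compact" includes "Hausdorff".

### Previous results

Two basic questions in Berkovich geometry are whether analytic spaces are locally contractible, and whether compact ones have finite homotopy type. Curves were treated in [Be90]. In higher dimension the main results are the following.

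- Berkovich [Be99] proved that generic fibres of polystable formal schemes retract onto polyhedra. He deduced that smooth spaces over a non-trivially valued field, and strictly analytic domains in them, are locally contractible.
- Hrushovski and Loeser [HL] answered both questions for semi-algebraic subsets of analytifications of quasi-projective varieties; see [Du13] for a survey. With Elkik's algebraization theorem [El], this covers rig-smooth strictly affinoid spaces.
- For general analytic spaces, tameness was known at the level of $\pi_0$. Abbes–Saito [AS] and Poineau [Po] controlled the connected components of the sets $\{|f|\ge\varepsilon\}$ by the reduced fibre theorem. Ducros [Du19] proved a graded substitute for that theorem, in order to control connected components in arbitrary flat affinoid families with geometrically reduced fibres.

Analytic singularities need not be algebraizable, even locally. To my knowledge, both questions were open for general analytic spaces.

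### New results

Let $X$ be a compact space, $G$ a finite group acting on it, and $\Phi$ a finite set of continuous real functions on $X$. A **tame retraction** of $(X,G,\Phi)$ is a continuous map $h:[0,1]\times X\to X$ with the following properties.

1. $h_0=\mathrm{id}$, and $h_uh_1=h_1h_u=h_1$ for all $u$.
2. Every $h_u$ commutes with $G$ and preserves every function in $\Phi$.
3. The *skeleton* $\Sigma=h_1(X)$ is homeomorphic to a compact real semi-algebraic set, in such a way that the elements of $G$ and $\Phi$ become semi-algebraic.

Thus $h$ is a strong deformation retraction onto a finite polyhedron. For a set $F$ of analytic functions, write $|F|=(|f|)_{f\in F}$.

**Theorem A.** *Suppose $k$ is non-trivially valued. Let $X$ be a strictly $k$-affinoid space, $G$ a finite group of automorphisms of $X$, and $F\subset\mathcal O(X)$ a finite set. Then $(X,G,|F|)$ has a tame retraction whose skeleton has dimension at most $\dim X$.*

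*Moreover, tame retractions of $(X_K,G,|F|)$ can be chosen compatibly for all complete extensions $K/k$. There is then a finite separable extension $k'/k$ such that $\Sigma_K\to\Sigma_{k'}$ is a homeomorphism whenever $K\supset k'$.*

**Theorem B.** *Let $k$ be arbitrary and let $X$ be a compact $k$-analytic space. Let $Z\subset X$ be a finite Boolean combination of compact analytic domains and Zariski closed subsets, for instance $Z=X$.*

1. *$Z$ has the homotopy type of a finite simplicial complex.*
2. *For $f\in\mathcal O(X)$ there is a finite partition of $[0,\infty)$ into intervals such that, for $\varepsilon\le\varepsilon'$ in the same interval, the inclusions*
$$Z\cap\{|f|\le\varepsilon\}\subset Z\cap\{|f|\le\varepsilon'\},\qquad Z\cap\{|f|\ge\varepsilon'\}\subset Z\cap\{|f|\ge\varepsilon\}$$
*are homotopy equivalences.*
3. *If $k$ is non-trivially valued and $X$ is strictly analytic, there is a finite separable extension $k'/k$ such that $Z_K\to Z_{k'}$ is a homotopy equivalence for every complete $K\supset k'$.*

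Part 2 extends the theorem of Abbes–Saito and Poineau from $\pi_0$ to the whole homotopy type.

**Theorem C.** *Every $k$-analytic space is locally contractible: each neighbourhood $U$ of a point $x$ contains an open neighbourhood of $x$ whose inclusion in $U$ is null-homotopic.*

*Suppose that $k$ is non-trivially valued and that $x$ has a neighbourhood isomorphic to a compact analytic domain in a strictly affinoid space. Then $x$ has a basis of contractible open neighbourhoods. This applies to all good strictly analytic spaces, and in particular to all boundaryless spaces.*

For general compact spaces we obtain a homotopy equivalence with a polyhedron, not an embedded skeleton. We do not address finiteness of the homotopy types of the fibres of an analytic morphism.

### Method

The outline of the induction comes from [HL]. One fibres the space in curves, retracts the fibres onto graphs, and then lifts an equivariant retraction of a finite cover of the base. The fibrewise retraction must stop at the "forward-branching" points. In [HL] the divisor that stops it is only generically finite over the base, and two further homotopies compensate for this.

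The main new ingredient is Proposition 4.3. It gives a stopping divisor that is finite over the *whole* affinoid base, also in the presence of wild ramification. The induction then stays within affinoid spaces, and needs algebraicity in only one variable at a time. Section 6 reduces arbitrary compact spaces to affinoid ones by a version of the Jouanolou–Thomason device.

### Results used

We use standard affinoid algebra [BGR], formal models [BL], and real semi-algebraic geometry [BCR] (Tarski–Seidenberg, cylindrical decomposition, triangulation, Hardt triviality). We also use three further results. An *ACVF* is an algebraically closed, non-trivially valued field of any rank. Valuations are written multiplicatively.

**(QE)** The theory ACVF eliminates quantifiers in the two-sorted language with field and value sorts [HHM, §2.1]. It is model complete, and its completions are determined by the characteristic and the residue characteristic.

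**(St)** Let $K$ be an algebraically closed valued field, and give $K(t)$ a Gauss valuation. Every finite extension $B/K(t)$ satisfies $\sum_x e_xf_x=[B:K(t)]$, where $x$ runs over the extensions of the valuation [Ku]. This generalizes the Grauert–Remmert stability theorem; see also [Du19, §1].

**(Sk)** Let $\varphi:C\to\mathbf P^1$ be a finite morphism of smooth projective connected curves over a complete rank one ACVF. There is a skeleton $\Gamma$ of $(\mathbf P^1,\infty)$ such that $\Gamma'=\varphi^{-1}(\Gamma)$ is a skeleton of $(C,\varphi^{-1}(\infty))$. For suitable vertex sets, whose points not above $\infty$ are of type 2, each edge of $\Gamma'$ maps homeomorphically onto an edge of $\Gamma$ [ABBR, Theorem A]. The complement of a skeleton is a disjoint union of open discs, and $b_1(\Gamma')\le g(C)$.

Until Section 6, $k$ is non-trivially valued, and we fix $\pi\in k$ with $0<|\pi|<1$. We write $T_n$ for the Tate algebra and $\mathbb D^n=\mathcal M(T_n)$. A *geometric point* of $\mathcal M(A)$ is a bounded $k$-homomorphism from $A$ to a complete algebraically closed extension of $k$.

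## 2. Elementary tools

**Lemma 2.1.** *Let $h$ be a tame retraction of $(X,G,\Phi)$.*

(a) *Let $f:X\to\mathbb R$ be continuous. Suppose $(\Phi,f)$ takes values in a semi-algebraic subset of $\mathbb R^\Phi\times\mathbb R$ with finite fibres over $\mathbb R^\Phi$. Then $h$ is tame for $\Phi\cup\{f\}$.*

(b) *$h$ restricts to a tame retraction of any $G$-stable subset defined by the vanishing of some elements of $\Phi$.*

(c) *If $G=G_1\times H$ and the elements of $\Phi$ are $H$-invariant, then $h$ induces a tame retraction of $(X/H,G_1,\Phi)$, with skeleton of the same dimension.*

*Proof.* (a) Along a trajectory $f$ takes finitely many values, so it is constant. By cylindrical decomposition, $\Sigma$ is a finite union of connected cells over each of which the graph of $f$ lies in the union of the graphs of continuous semi-algebraic functions $w_1<\dots<w_j$. On each cell, $f$ equals one of these functions.

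(b) is clear. For (c), embed $\Sigma$ by $x\mapsto(\gamma x)_{\gamma\in H}$, so that $H$ acts by permuting coordinates. Generators of the ring of invariant polynomials then identify $\Sigma/H$ with a compact semi-algebraic set having the required properties. ∎

### Inflation

Let $U$ be affinoid, and let $z$ be a point of the closed polydisc over $U$ with all radii equal to $r$. For $0\le u\le r$, define a point $z^u$ in the same fibre by
$$|f(z^u)|=\max_I|\partial_If(z)|\,u^{|I|}.\tag{1}$$
Here the $\partial_I$ are the divided derivatives in the polydisc coordinates. This is Berkovich's construction [Be90, §6.1].

The right side is a Gauss norm of the Taylor expansion of $f$ at $z$. So it is a multiplicative seminorm, and it is continuous in $(z,u)$. We have
$$z^0=z,\qquad (z^u)^{u'}=z^{\max(u,u')},\qquad |f(z^u)|\ge|f(z)|,$$
and $z^r$ is the Gauss point of the fibre. The construction commutes with base change. It is unchanged if the coordinates are multiplied by functions on $U$ of absolute value $1$.

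The same formula applies to the affine line over a complete algebraically closed field $K$. There it reads
$$|(t-a)(z^u)|=\max(|(t-a)(z)|,u)\qquad(a\in K).\tag{2}$$
Put $r(z)=\inf_a|(t-a)(z)|$. Then $z^u=z$ for $u\le r(z)$, and otherwise $z^u$ is the maximal point of a closed disc of radius $u$.

### Perturbing a cover

The next lemma is a standard form of Hensel's lemma; compare [El].

**Lemma 2.2.** *Let $O$ be a $\pi$-adically complete $k^\circ$-algebra. Let $P,Q\in O[y]$ be monic of the same degree, and let $\Delta$ be the discriminant of $P$. If $Q\equiv P \pmod{\pi\Delta^2}$, then $O[y]/(Q)\simeq O[y]/(P)$ over $O$.*

*Proof.* In $B=O[y]/(P)$ put $p=P'(y)$. Then $\Delta=pb$ for some $b\in B$. Write $Q=P+\pi\Delta^2R$. For some $U\in B[Z]$,
$$Q(y+pZ)=p^2\bigl(Z+Z^2U(Z)+\pi b^2R(y+pZ)\bigr).$$
By Hensel's lemma the bracket has a root in $\pi B$. So $Q$ has a root in $B$ congruent to $y$ modulo $\pi$. The resulting map $O[y]/(Q)\to B$ is the identity modulo $\pi$ in the monomial bases, hence is an isomorphism. ∎

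### Lifting a homotopy

**Lemma 2.3.** *Let $\varphi:X\to Y$ be a continuous open map of compact spaces with finite fibres. Let $v$ be a homotopy on $Y$ with $v_0=\mathrm{id}$. Suppose that, for every $z\in Y$, the function $u\mapsto\#\varphi^{-1}(v_uz)$ is right-continuous.*

*Then each trajectory of $v$ has a unique forward lift from any prescribed point above it at any prescribed time. The lifts starting at time $0$ form a continuous homotopy $\tilde v$ on $X$.*

*Proof.* Pull $\varphi$ back along a trajectory. This gives an open proper map to $[0,1]$. Choose disjoint neighbourhoods of the points over a time $u_0$. By openness, each meets every nearby fibre. By the hypothesis on cardinalities, the map is therefore a trivial covering over some interval $[u_0,u_0+\varepsilon]$. So lifts exist and are unique locally to the right.

A lift on $[u_0,u_1)$ has a limit at $u_1$, because its cluster set is a non-empty connected subset of a finite fibre. Also, two lifts agree on a closed set. Global existence and uniqueness follow.

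For continuity, let $\mathcal L$ be the closed subset of $C([0,1],X)$ consisting of the paths $\gamma$ with $\varphi\gamma(u)=v_u\varphi\gamma(0)$. Let $\mathcal U$ be an open cover of $X$. Every point of $Y$ has an open neighbourhood whose preimage is a disjoint union of open sets, each inside a member of $\mathcal U$. By compactness there is $\varepsilon>0$ such that every trajectory maps every interval of length $\varepsilon$ into such a neighbourhood. Hence every $\gamma\in\mathcal L$ maps every such interval into a member of $\mathcal U$.

So $\mathcal L$ is equicontinuous, and it is compact by Ascoli's theorem. Evaluation at $0$ is a continuous bijection $\mathcal L\to X$, hence a homeomorphism. Its inverse defines $\tilde v$. ∎

## 3. Gauss valuations in families

The results of this section are variants of finiteness results in [HL, Ch. 7] and [Du12]. We give direct proofs. Valuations here have arbitrary rank.

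Let $L$ be a valued field and $B$ a finite $L$-algebra. Let $\mathrm{Val}(B/L)$ be the finite set of valuations on $B$, with kernels allowed, that extend the valuation of $L$. They are all induced by $L$-homomorphisms into a fixed valued algebraic closure of $L$. So for any valued extension $L'/L$, the restriction map
$$\mathrm{Val}(B\otimes_LL'/L')\longrightarrow\mathrm{Val}(B/L)\tag{3}$$
is surjective.

For $b\in B$, let $\nu(b)$ be the number of distinct values $x(b)$ with $x\in\mathrm{Val}(B/L)$. It can be read from the Newton polygon of the characteristic polynomial of $b$. If $L$ is non-trivially valued, then
$$\#\mathrm{Val}(B/L)=\max_b\nu(b).\tag{4}$$
Indeed, any two distinct valuations differ on some unit of $B$. A suitable product of powers of these units separates all pairs, because value groups are torsion-free. In particular, $\#\mathrm{Val}(B/L)$ is a first-order property of the structure constants of $B$ in the valued field $L$.

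**Lemma 3.1.** *Let $K$ be an algebraically closed valued field, possibly trivially valued. Let $L=K(t)$ carry the Gauss valuation of radius $r$. The map (3) is bijective in each of the following cases.*

(i) *$r=1$ and the residue extension $\tilde L'/\tilde L$ is regular.*

(ii) *$L'=K'(t)$ with the Gauss valuation of radius $r$, where $K'\supset K$ is algebraically closed and $r\in|K'^\times|$.*

*Proof.* We may assume that $B$ is a field. It suffices to show that $f_{x'}\ge e_xf_x$ whenever $x'$ lies over $x$. Bijectivity then follows from (St), surjectivity, and the fundamental inequality $\sum f_{x'}\le[B:L]$.

(i) Here $e_x=1$, since $|L^\times|$ is divisible. By regularity, the residue field of $x$ is linearly disjoint from $\tilde L'$ over $\tilde L$. Thus $f_{x'}\ge f_x$.

(ii) If $r\in|K^\times|$, rescale and apply (i). Otherwise $\tilde L=\tilde K$, so $f_x=1$. The value group of $x$ is $|K^\times|\cdot r^{\mathbb Z/e}$, where $e=e_x$. Choose $b\in B$ such that $b^e/t$ has residue $1$, and choose $\lambda\in K'$ with $|\lambda|^e=r$. The residue of $t/\lambda^e$ generates the rational function field $\tilde L'$ over $\tilde K'$, and the residue of $b/\lambda$ is an $e$-th root of it. Hence $f_{x'}\ge e$. ∎

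Fix integers $d,\ell,m\ge1$ and put $M=d(\ell+1)$. For a ring $R$ and $c=(c_{ij})\in R^M$, set
$$Q_c=y^d+\sum_{i\le\ell,\ j<d}c_{ij}t^iy^j,\qquad B_c=R[t,y_1,\dots,y_m]\big/\bigl(Q_c(t,y_1),\dots,Q_c(t,y_m)\bigr).$$
The algebra $B_c$ is free of rank $d^m$ over $R[t]$. Let $\Delta_c\in R[t]$ be the discriminant of $Q_c$ in $y$.

Let $K$ be an ACVF, $c\in K^M$, $a\in K$ and $r\in|K|$. Put $|\sum p_i(t-a)^i|_{a,r}=\max|p_i|r^i$. Let $V_c(a,r)$ be the set of valuations $B_c\to|K|$ extending $|\cdot|_{a,r}$, and let $n_c(a,r)\le d^m$ be its cardinality. For $r>0$ this set is $\mathrm{Val}(B_c\otimes K(t)/K(t))$. For $r=0$ it is the set of $K$-points above $t=a$.

**Lemma 3.2.** *The function $(c,a,r)\mapsto n_c(a,r)$ is definable without parameters, uniformly in all ACVFs.*

*Proof.* The case $r=0$ is clear. An affine change of $t$ reduces the other case to $(a,r)=(0,1)$. Write $n(c)=n_c(0,1)$.

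Let $n^N(c)$ be the maximum of $\nu(b)$ over those $b\in B_c$ whose coordinates in the monomial basis have degree at most $N$ in $t$. Each $n^N$ is definable, and $n=\sup_Nn^N$ by (4). We show that $n=n^N$ for some $N$.

Otherwise, choose $(K_N,c_N)$ with $n^N(c_N)<n(c_N)$ for every $N$. Let $(K,c)$ be a non-principal ultraproduct. Let $L'$ be the corresponding ultraproduct of the Gauss-valued fields $K_N(t)$. It is a valued extension of $L=K(t)$, and $\tilde L'$ is the ultraproduct of the fields $\tilde K_N(t)$.

The extension $\tilde L'/\tilde K(t)$ is regular (compare [DS]). Indeed, if $(p_N)\in\tilde L'$ satisfies a polynomial equation over $\tilde K[t]$, the rational root test bounds the degrees of almost all $p_N$. So $(p_N)\in\tilde K(t)$. In characteristic $p$ the extension is separable, because $\tilde K$ is perfect and $t$ is not a $p$-th power in $\tilde L'$.

By Lemma 3.1(i), formula (4) and Łoś's theorem, $n(c)=n(c_N)$ for almost all $N$. Choose $N_0$ with $n(c)=n^{N_0}(c)$. Then $n(c_N)=n^{N_0}(c_N)$ for almost all $N$, a contradiction. ∎

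Now let $R$ be a ring, $c\in R^M$ and $\alpha\in R$. For a homomorphism $s:R\to K$ to an ACVF, write $V_s(\alpha,r)=V_{s(c)}(s(\alpha),r)$. Its elements can be evaluated on $B_c$. For $E\subset B_c$ write $x(E)=(x(b))_{b\in E}$.

**Lemma 3.3.** *Let $E\subset B_c$ be finite. There are a finite set $F'\subset R$ and a Boolean combination $\Psi$ of monomial inequalities such that, for all $s:R\to K$, $r\in|K|$ and $\xi\in|K|^E$,*
$$\xi\in\{x(E):x\in V_s(\alpha,r)\}\iff\Psi\bigl(|s(F')|,r,\xi\bigr).$$

*Proof.* In a larger ACVF, choose $\theta$ with $|p(\theta)|=|p|_{s(\alpha),r}$ for all $p\in K[t]$. The left side says that there are roots $y_1,\dots,y_m$ of $Q_{s(c)}(\theta,y)$ with $|b(\theta,y_1,\dots,y_m)|=\xi_b$ for all $b\in E$.

By (QE), this is a Boolean combination of monomial inequalities in $\xi$ and finitely many values $|s(p)(\theta)|$, with $p\in R[t]$ independent of $s$. Write $p=\sum p_i(t-\alpha)^i$ and substitute $|s(p)(\theta)|=\max|s(p_i)|r^i$. ∎

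**Lemma 3.4.** *Suppose $R$ is a domain over which every monic polynomial splits. There is a finite set $E\subset B_c$ such that $x\mapsto x(E)$ is injective on $V_s(\alpha,r)$ for all $s:R\to K$ and all $r\in|K|$.*

*Proof.* First fix $(K,s,r)$. The field $K_0=\mathrm{Frac}\,s(R)$ is algebraically closed. If $r>0$, Lemma 3.1(ii) shows that distinct elements of $V_s(\alpha,r)$ have distinct restrictions to $B_c\otimes_{R[t]}K_0(t)$. After clearing denominators, they differ on an element of $B_c$. The same is true for $r=0$, since the points of the fibre have coordinates in $s(R)$. So some finite $E$ works for $(K,s,r)$.

By Lemmas 3.2 and 3.3, "$E$ works for $(K,s,r)$" is a first-order statement, with constants for $r$ and for the elements of $R$. By the compactness theorem, finitely many sets $E$ suffice for all triples. Take their union. ∎

## 4. Critical discs

Let $K$ be an ACVF and $c\in K^M$. Call a closed disc $D(a,r)$, with $r\in|K^\times|$, **critical** for $c$ if
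$$n_c(a,r')>n_c(a,r)\quad\text{for all } r'>r \text{ sufficiently close to } r.$$
These discs are the images of the forward-branching points of [HL]. By Lemma 3.2, being critical is a first-order condition.

When $K$ is complete of rank one, let $n(z)$ be the number of points of $(\operatorname{Spec}B_c)^{\rm an}$ above $z\in\mathbf A^{1,\rm an}_K$. At the maximal point of $D(a,r)$ it equals $n_c(a,r)$.

**Lemma 4.1.** *Assume $\Delta_c\ne0$.*

(a) *The number of critical discs is bounded in terms of $d,\ell,m$ only.*

(b) *Let $K$ be complete of rank one. Suppose $z$ is neither a zero of $\Delta_c$ nor the maximal point of a critical disc. Then $n(z^u)=n(z)$ for all $u>r(z)$ sufficiently close to $r(z)$.*

*Proof.* A bound as in (a) is a first-order statement, and every completion of ACVF has a complete rank one model. So we may assume throughout that $K$ is complete of rank one.

The curve $\operatorname{Spec}B_c$ is reduced, and it is étale over $\{\Delta_c\ne0\}$. Over that locus it is the disjoint union of open subsets of the smooth projective models of its components. By Bézout's theorem, the number, degrees and genera of these components are bounded in terms of $d,\ell,m$.

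Let $\varphi:C\to\mathbf P^1$ be one of these models, let $n_C$ count the points in its fibres, and choose $\Gamma,\Gamma'$ as in (Sk). Since $\varphi$ is open, $n_C(z^u)\ge n_C(z)$ for $u$ near $r(z)$.

Suppose $z\notin\Gamma$. Over the component of the complement of $\Gamma$ containing $z$, the map $\varphi$ is a disjoint union of finite maps of open discs. For $u$ slightly larger than $r(z)$, the preimage of the closed disc with maximal point $z^u$ is a disjoint union of closed discs, each mapping onto it. Each contains exactly one point above $z^u$ and at least one above $z$. Hence $n_C(z^u)=n_C(z)$. This equality also holds if $z$ is interior to an edge of $\Gamma$.

Suppose $z\ne\infty$ is a vertex of $\Gamma$. For $u$ slightly larger than $r(z)$, the number $n_C(z^u)$ equals the number $n_C^+(z)$ of edges of $\Gamma'$ above the edge leading from $z$ towards $\infty$. Each edge of $\Gamma$ arises in this way from exactly one vertex. Therefore
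$$\sum_{z\ne\infty}\bigl(n_C^+(z)-n_C(z)\bigr)=\#\{\text{edges of }\Gamma'\}-\#\{\text{vertices of }\Gamma'\}+n_C(\infty)\le g(C)+\deg\varphi.$$
All terms on the left are non-negative. Summing over the components proves both assertions. ∎

**Lemma 4.2.** *There is a non-zero polynomial $g\in k[\mathbf c,t]$, in $M+1$ variables, with the following property. If $K\supset k$ is an ACVF and the coordinates of $c\in K^M$ are algebraically independent over $k$, then every critical disc for $c$ contains a zero of $g(c,t)$.*

*Proof.* Suppose not. Finitely many candidates for $g$ can be replaced by their product. So the compactness theorem gives such a pair $(K,c)$ and a critical disc containing no zero of $g(c,t)$ for any $g\neq0$. This disc misses the algebraic closure $K_0$ of $k(c)$ in $K$.

But $K_0$ is an elementary submodel of $K$, and $\Delta_c\ne0$ since $c$ is generic. By Lemma 4.1(a), the two fields have the same finite number of critical discs. Hence every critical disc in $K$ has a centre in $K_0$, a contradiction. ∎

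The polynomial $g(c,t)$ may vanish identically for special $c$. We now use its derivatives with respect to $\mathbf c$ to obtain one monic polynomial that works in every fibre.

**Proposition 4.3.** *Let $S=\mathcal M(A)$ be strictly affinoid and let $c\in(A^\circ)^M$. Suppose that $\omega\in A^\circ[t]$ is monic of positive degree, that $\lambda\in k^\times$, and that*
$$|\lambda\omega|\le|\Delta_c|\quad\text{on } S\times\mathbb D.$$
*Then there is a monic multiple $\Omega\in A[t]$ of $\omega$ with the following property. For every geometric point $s$ of $S$, each critical disc $D(a,r)$ for $s(c)$ with $|a|\le1$ and $r<1$ contains a zero of $s(\Omega)$.*

*Proof.* Take $g$ as in Lemma 4.2, scaled to have Gauss norm $1$. Let $N$ exceed its total degree. Write $g(\mathbf c+\mathbf Z,t)=\sum_\beta g_\beta(\mathbf c,t)\mathbf Z^\beta$, and put
$$\Omega_\beta=\omega^{2N}+(\pi\lambda^2)^{-N}g_\beta(c,t),\qquad \Omega=\omega\prod_{|\beta|<N}\Omega_\beta .$$
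These polynomials are monic. Their zeros are allowed to lie outside the unit disc.

Fix $s:A\to K$ and omit it from the notation. Let $D=D(a,r)$ be a critical disc as in the statement. We may assume that $\omega$ has no zero in $D$. Then $\Delta_c$ has no zero in some disc $D'=D(a,r')$, with $r'\in|K^\times|$ and $r<r'\le1$. Put
$$\mu=\pi\Delta_c(a)^2,\qquad \varepsilon=|\mu|<1,\qquad O=\mathcal O(D')^\circ .$$
The function $\Delta_c/\Delta_c(a)$ is a unit of $O$, so $\pi\Delta_c^2O=\mu O$.

*Step 1: $r\ge\varepsilon$.* Otherwise we may take $r'\le\varepsilon$. Then $Q_c(t,y)\equiv Q_c(a,y)\pmod{\mu O}$. By Lemma 2.2 the cover is split over $D'$, so $D$ is not critical.

*Step 2: a generic perturbation.* Give $K(\zeta_1,\dots,\zeta_M)$ the Gauss norm, and let $K'$ be its completed algebraic closure. Put $c'=c+\mu\zeta$. The coordinates of $c'$ are algebraically independent over $k$.

By model completeness, $D_{K'}$ is critical for $c$. By Lemma 2.2, the covers defined by $c$ and $c'$ are isomorphic over $D'_{K'}$. So $D_{K'}$ is critical for $c'$, and it contains a zero of $g(c',t)$.

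*Step 3: extracting a coefficient.* A non-zero polynomial $\sum p_i(t-a)^i$ has a zero in $D$ exactly when $\max|p_i|r^i$ is attained at some $i\ge1$. Write $g_\beta(c,t)=\sum_i g_{\beta i}(t-a)^i$. Then
$$|g(c',t)|_{a,r}=\max_{\beta,i}\ |g_{\beta i}|\,\varepsilon^{|\beta|}r^i.\tag{5}$$
By Step 2, this maximum is attained at a pair $(\beta,i)$ with $i\ge1$. For this $\beta$, the polynomial $g_\beta(c,t)$ has a zero in $D$.

The $g_{\beta i}$ are the coefficients of the translate of $g$ by the integral point $(c,a)$. So one of them has absolute value $1$. By Step 1, the maximum (5) is at least $\varepsilon^{N-1}$. For the chosen $\beta$ it follows that
$$|g_\beta(c,t)|_{a,r}\ \ge\ \varepsilon^{N-1}\ >\ \varepsilon^N\ \ge\ |(\pi\lambda^2\omega^2)^N|_{a,r}.$$
Adding a polynomial of strictly smaller norm does not change the indices at which the maximum is attained. Hence $\Omega_\beta$ has a zero in $D$. ∎

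## 5. Proof of Theorem A

Let $X=\mathcal M(B)$ be non-empty. The algebra $B^G$ is strictly affinoid and $B$ is finite over it [BGR, 6.3.3]. Noether normalization gives a finite $G$-invariant morphism $X\to\mathbb D^{\dim X}$.

We prove the following statement by induction on $n$: *if there is a finite $G$-invariant morphism $\varphi:X\to\mathbb D^n$, then $(X,G,|F|)$ has a tame retraction with skeleton of dimension at most $n$.* For $n=0$ the space is finite, and the constant homotopy works. Let $n\ge1$.

### Step 1. Reduction to a standard cover

We may assume $B$ is reduced. Choose a $G$-stable set of generators $b_1,\dots,b_m$ of $B$ over $T_n$, and a monic $P_0\in T_n[y]$ that kills all of them.

Choose a power $q$ of the characteristic exponent of $k$ such that the $q$-th powers of the roots of $P_0$ are separable over $\mathrm{Frac}\,T_n$. Let $P$ be the monic polynomial whose roots are these powers, each taken once. Since $T_n$ is normal, $P\in T_n[y]$. Its discriminant $\Delta$ is non-zero. As $P_0(y)$ divides a power of $P(y^q)$, we have $P(b_i^q)=0$. After scaling the $b_i$ by a common constant, we may assume $P\in T_n^\circ[y]$.

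The homomorphism
$$T_n[y_1,\dots,y_m]/(P(y_1),\dots,P(y_m))\longrightarrow B,\qquad y_i\mapsto b_i^q,$$
is equivariant, where $G$ permutes the $y_i$. Its image contains $f^q$ for every $f\in B$. It therefore identifies $X$ homeomorphically with the zero locus of its kernel, and this remains true after any ground field extension.

Replace $F$ by lifts of the $f^q$, together with generators of the kernel. By Lemma 2.1(a) and (b), we may now assume that
$$B=T_n[y_1,\dots,y_m]/(P(y_1),\dots,P(y_m)),$$
with $G$ permuting the $y_i$. In particular $\varphi$ is finite and flat, hence open [Be93, 3.2.7].

### Step 2. Algebraization in one variable

Consider $\Delta$ and the non-zero coefficients of the characteristic polynomials over $T_n$ of the elements of $F$. After an automorphism of $T_n$, all of them are distinguished in the last variable $t$ [BGR, 5.2.4]. Put
$$A=T_{n-1},\qquad S=\mathcal M(A),\qquad Y=\mathbb D^n=S\times\mathbb D.$$

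By Weierstrass preparation, each of these functions is a unit times a monic polynomial in $A^\circ[t]$. Call these polynomials $\omega_0,\omega_1,\dots,\omega_j$, where $\omega_0$ corresponds to $\Delta$. Units of $T_n$ have constant absolute value. In particular $\Delta=\lambda u_0\omega_0$, with $0\ne\lambda\in k^\circ$ and $u_0\in(T_n^\circ)^\times$.

It suffices to construct a tame retraction for $\Phi=\{|\omega_0|,\dots,|\omega_j|\}$. Indeed, let $\sum a_if^i=0$ be the characteristic equation of $f\in F$. At any point, $|f|$ is either zero or one of the numbers $|a_i/a_{i'}|^{1/(i'-i)}$, with $i<i'$ and $a_ia_{i'}\ne0$ at that point. So Lemma 2.1(a) applies.

Divide each coefficient of $P$ by $\omega_0^2$, and approximate the quotient by a polynomial in $t$ modulo $\pi\lambda^2$. This gives a monic $Q\in A^\circ[t][y]$ with $Q\equiv P\pmod{\pi\Delta^2T_n^\circ}$. By Lemma 2.2, we may replace $P$ by $Q$, compatibly with the permutations of the $y_i$.

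Write $Q=Q_c$ with $c\in(A^\circ)^M$. Since $\Delta_c\equiv\Delta\pmod{\pi\Delta^2}$, we have $|\Delta_c|=|\lambda\omega_0|$ on $Y$. Apply Proposition 4.3 to
$$\omega=t\,\omega_0\omega_1\cdots\omega_j,$$
and let $\Omega$ be the resulting monic polynomial.

### Step 3. Retraction in the fibres

For $z\in Y$, choose a point $\bar z$ above it in a geometric fibre of $Y\to S$, and put
$$\tau(z)=\min_{\Omega(\alpha)=0}|(t-\alpha)(\bar z)|.$$
This is independent of the choices. It is continuous, because it is visibly continuous after pulling back to a finite surjective cover of $S$ that splits $\Omega$. Also $\tau\le1$, since $\Omega(0)=0$.

Using inflation in the variable $t$, define
$$v_u(z)=z^{\min(u,\tau(z))}.$$
By (2), this homotopy preserves every $|t-\alpha|$ on the geometric fibres. So it preserves $\tau$ and $\Phi$, and $v_uv_{u'}=v_{\max(u,u')}$. Put $\Lambda=v_1(Y)$. In a geometric fibre, the image of $v_1$ is the finite tree
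$$\{\,|\cdot|_{\alpha,r}\ :\ \Omega(\alpha)=0,\ |\alpha|\le1,\ 0\le r\le1\,\}.\tag{6}$$

We check the hypothesis of Lemma 2.3, first on a geometric fibre. Let $\bar z$ be a point of that fibre and let $u_0<1$. If $u_0<r(\bar z)$ or $u_0\ge\tau(\bar z)$, the trajectory is constant just to the right of $u_0$.

Otherwise $z_0=\bar z^{u_0}$ satisfies $r(z_0)=u_0<\tau(z_0)$. So $z_0$ is not a zero of $\Omega$, hence not a zero of $\Delta_c$. Nor is it the maximal point of a critical disc: by Proposition 4.3 that disc would contain a zero of $\Omega$, which would give $\tau(z_0)\le u_0$. Lemma 4.1(b) now gives right-continuity at $u_0$. Thus $v$ lifts uniquely on each geometric fibre of $X\to S$.

Next let $z\in Y$ lie over $s\in S$. Let $K$ be the completed algebraic closure of $\mathcal H(s)$, and let $\bar z\in\mathbb D_K$ lie over $z$. By uniqueness, the lifted homotopy on $(X_s)_K$ commutes with the Galois group. So it descends to maps of the quotient $X_s$ [Be90, 1.3.6].

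To check right-continuity at $u_0$, we may replace $z$ and $\bar z$ by their images under $v_{u_0}$. For $u$ slightly larger than $u_0$, the lifted map at time $u$ sends the fibre over $\bar z$ onto the fibre over $v_u\bar z$; this is the local triviality in the proof of Lemma 2.3. The descended map therefore sends $\varphi^{-1}(z)$ onto $\varphi^{-1}(v_uz)$. Hence $\#\varphi^{-1}(v_uz)\le\#\varphi^{-1}(z)$. The reverse inequality, for $u$ near $u_0$, follows from openness.

Lemma 2.3 now gives a continuous lift $\tilde v$ on all of $X$. It preserves $\Phi$. By uniqueness of lifts, it commutes with $G$, fixes $\Lambda_X=\varphi^{-1}(\Lambda)$ pointwise, and satisfies $\tilde v_1\tilde v_u=\tilde v_1$. The image of $\tilde v_1$ is $\Lambda_X$.

### Step 4. Coordinates on the family of graphs

Let $A^+$ be the integral closure of $A$ in an algebraic closure of its fraction field. Apply Lemma 3.4 over $A^+$ to each root $\alpha$ of $\Omega$. Let $E$ be the union of the resulting sets, together with the functions $t-\alpha$ and $\omega_i$.

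Choose a finite normal extension of $\mathrm{Frac}\,A$ containing the coefficients of all elements of $E$. Let $A'$ be the integral closure of $A$ in it, and let $H$ be its automorphism group over $\mathrm{Frac}\,A$. Since $A$ is Japanese [BGR, 5.3.1], the space $S'=\mathcal M(A')$ is finite over $S$.

Since $A$ is normal, $H$ acts transitively on each geometric fibre of $S'\to S$ [Bo, Ch. V, §2, no. 3]. Let $\Lambda'\subset X\times_SS'$ be the preimage of $\Lambda_X$. It is compact, and $\Lambda'/H=\Lambda_X$. Enlarge $E$ so that it is stable under $G\times H$.

**Claim.** *There are a finite set $F'\subset A'$ and a semi-algebraic set $W\subset\mathbb R^{F'}\times\mathbb R^E$ such that the projection to $S'$ and the map $|E|$ define an equivariant homeomorphism*
$$\Lambda'\ \xrightarrow{\ \sim\ }\ \{(s',\xi)\in S'\times\mathbb R^E:\ (|F'|(s'),\xi)\in W\}.\tag{7}$$
*The fibres of the right side over $S'$ have dimension at most one.*

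Here $G\times H$ acts on $S'$ through $H$, and on $\mathbb R^E$ by permuting coordinates.

*Proof of the claim.* Given $s'\in S'$, choose a complete algebraically closed extension $K$ of $\mathcal H(s')$ with $|K|=\mathbb R_{\ge0}$. Extend $A'\to K$ to $A^+$.

The homotopy $v$ commutes with the base change $S'\to S$. Since this map has finite fibres, a trajectory lying over a constant trajectory is constant. So the preimage of $\Lambda$ in $S'\times\mathbb D$ is again the image of $v_1$. By (6), the fibre $\Lambda'_{s'}$ is the image of the set
$$\mathcal V=\bigcup_{\Omega(\alpha)=0,\ |\alpha(s')|\le1}\ \ \bigcup_{0\le r\le1}V_{s'}(\alpha,r).$$

The map $x\mapsto x(E)$ is injective on $\mathcal V$. First, the values $x(t-\alpha)$ determine the restriction of $x$ to $K[t]$: their minimum is the radius, and any root attaining the minimum is a centre. Lemma 3.4 then shows that $x(E)$ determines $x$.

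This injective map factors through the surjection $\mathcal V\to\Lambda'_{s'}$. So $|E|$ is injective on $\Lambda'_{s'}$. Thus $\Lambda'\to S'\times\mathbb R^E$ is a continuous injection of a compact space, hence an embedding.

Lemma 3.3 describes the image of each $V_{s'}(\alpha,r)$. Let $F'$ contain the roots $\alpha$ and the finite sets supplied by that lemma. Taking the union over $\alpha$ and eliminating $r$ by Tarski–Seidenberg gives $W$.

Finally, on each fibre the semi-algebraic function $\xi\mapsto\min_\alpha\xi_{t-\alpha}$ has finite fibres. This gives the bound on the dimension. ∎

### Step 5. Retraction along the base

By induction, $(S',H,|F'|)$ has a tame retraction $h'$, with skeleton $\Sigma'$ of dimension at most $n-1$. In the coordinates (7), define a homotopy on $\Lambda'$ by
$$(s',\xi)\longmapsto(h'_u(s'),\xi).\tag{8}$$
It is well defined because $h'$ preserves $|F'|$. It commutes with $G\times H$. It preserves $\Phi$, since the $|\omega_i|$ are among the coordinates of $\xi$. Its skeleton is
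$$\{(s',\xi)\in\Sigma'\times\mathbb R^E:\ (|F'|(s'),\xi)\in W\}.\tag{9}$$
This is a compact semi-algebraic set of dimension at most $n$, on which $G\times H$ and $\Phi$ are semi-algebraic.

By Lemma 2.1(c), the homotopy (8) induces a tame retraction $w$ of $(\Lambda_X,G,\Phi)$. Put
$$h_u=\tilde v_{2u}\quad(u\le\tfrac12),\qquad h_u=w_{2u-1}\tilde v_1\quad(u\ge\tfrac12).$$
Since $\tilde v$ fixes $\Lambda_X$ and $\tilde v_1\tilde v_u=\tilde v_1$, this is a tame retraction of $(X,G,\Phi)$. The induction is complete.

### Step 6. Extension of the ground field

We carry the second assertion of Theorem A through the same induction. For $n=0$, take a finite Galois extension $k'$ containing the maximal separable subextensions of the residue fields of $X$.

For $n\ge1$, keep the data $Q,\Omega,A',H,E,F',W$ chosen over $k$. The properties of these data used in Steps 3–5 hold at all geometric points of $S$ and $S'$. They therefore hold after any complete extension $K/k$.

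The homotopies $\tilde v$ over the various fields are compatible, by uniqueness of lifts. The homotopies (8) are compatible by induction. If $\Sigma'_K\to\Sigma'_{k'}$ is a homeomorphism, then so are the induced maps on the sets (9) and on their quotients by $H$. This proves Theorem A. ∎

## 6. Arbitrary analytic spaces

Call a continuous map $p:Y\to X$ **shrinkable** if it has a continuous section $\sigma$ such that $\sigma p$ is homotopic to $\mathrm{id}_Y$ over $X$. Composites of shrinkable maps are shrinkable. If $p$ is shrinkable, then $p^{-1}(Z)\to Z$ is a homotopy equivalence for every subset $Z\subset X$.

The next result adapts the device of Jouanolou and Thomason [We, §4].

**Proposition 6.1.** *Let $k$ be arbitrary and let $X$ be a compact $k$-analytic space. There are a non-trivially valued complete extension $K/k$, a strictly $K$-affinoid space $Y$, and a morphism $Y\to X_K$ such that the composite $p:Y\to X$ is shrinkable.*

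*If $k$ is non-trivially valued and $X$ is strictly analytic, one can take $K=k$, and $p$ remains shrinkable after every ground field extension.*

*Proof.* **Reduction to the strict case.** For $r\notin|k^\times|^{\mathbb Q}$, let $k_r$ be the field $k\{r^{-1}T,rT^{-1}\}$. Then $X_{k_r}$ is the locus $|T|=r$ in the closed disc of radius $r$ over $X$. Inflation preserves this locus and contracts it, over $X$, onto the Gauss section. Continuity can be checked on a finite affinoid cover of $X$. So $X_{k_r}\to X$ is shrinkable.

Cover $X$ by finitely many affinoid domains, and cover their pairwise intersections in the same way. Only finitely many radii occur in presentations of these domains. So finitely many extensions of the above kind make the field non-trivially valued and the space strictly analytic. We now assume both properties.

**A formal model with enough line bundles.** Let $\mathfrak X$ be an admissible formal model of $X$ ([BL], [Be93, §1.6]), with a finite affine open cover $(\mathfrak U_i)$. Choose coherent open ideals $\mathcal I_i$ with zero loci $\mathfrak X\setminus\mathfrak U_i$. Let $b:\mathfrak X'\to\mathfrak X$ be the admissible blow-up of $\mathcal I=\prod\mathcal I_i$.

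Each $\mathcal I_i\mathcal O_{\mathfrak X'}$ is invertible. Its dual $\mathcal N_i$ has a canonical section $\nu_i$, whose non-vanishing locus is $b^{-1}(\mathfrak U_i)$. The standard affine charts of the blow-up over $\mathfrak U_i$ are the non-vanishing loci of sections $\gamma$ of $\mathcal I\mathcal O_{\mathfrak X'}$ over $b^{-1}(\mathfrak U_i)$.

Work modulo $\pi$, on the quasi-compact and quasi-separated scheme $\mathfrak X'_0$. For large $e$, the section $\gamma\nu_i^e$ extends to a global section of $\mathcal I\mathcal O_{\mathfrak X'}\otimes\mathcal N_i^e$ modulo $\pi$. After one more multiplication by $\nu_i$, its non-vanishing locus is exactly the given chart.

We thus obtain line bundles $\mathcal L_1,\dots,\mathcal L_N$ on $\mathfrak X'$, and global sections $s_j$ of $\mathcal L_j/\pi\mathcal L_j$ whose non-vanishing loci are affine and cover $\mathfrak X'_0$.

**The affinoid space.** Let $\mathfrak V\to\mathfrak X'$ be the formal vector bundle defined by the completed symmetric algebra of $\bigoplus\mathcal L_j$. The $s_j$ are functions on its reduction $\mathfrak V_0$ modulo $\pi$. Let $\mathfrak Y\subset\mathfrak V$ be the open formal subscheme where $\sum s_j$ is invertible.

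The $s_j$ generate the unit ideal of $\Gamma(\mathfrak Y_0,\mathcal O)$. The non-vanishing locus of $s_j$ in $\mathfrak Y_0$ is a principal open subset of a vector bundle over an affine scheme, so it is affine. Hence $\mathfrak Y_0$ is affine [Ha, Ex. II.2.17]. So $\mathfrak Y$ is affine, and its generic fibre $Y$ is strictly affinoid.

Let $U\subset X$ be the generic fibre of an affine open subset of $\mathfrak X'$ on which all $\mathcal L_j$ are trivial. Over $U$, the space $Y$ is
$$\Bigl\{\,\bigl|\textstyle\sum a_jT_j\bigr|=1\Bigr\}\subset U\times\mathbb D^N,$$
where the $a_j$ lift the $s_j$ and $\max|a_j|=1$ everywhere on $U$.

We have $|\sum a_jT_j|\le1$ on the whole polydisc, and inflation does not decrease absolute values. So inflation preserves this locus and contracts it onto the Gauss section, which the locus contains. A change of trivializations multiplies the $T_j$ by functions of absolute value $1$. The sections and homotopies therefore agree on overlaps, and they glue along the finite closed cover of $X$ by such sets $U$. The same argument applies after any ground field extension. ∎

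### Proof of Theorem B

Take $p:Y\to X$ as in Proposition 6.1. By the Gerritzen–Grauert theorem, a compact analytic domain in $Y$ is a finite union of rational domains; see [Du03, Lemme 2.4] for non-strict domains. A Zariski closed subset of $Y$ is the zero locus of finitely many functions. So
$$p^{-1}(Z)=|F|^{-1}(W)$$
for a finite set $F\subset\mathcal O(Y)$ and a semi-algebraic set $W\subset\mathbb R^F$. For part 2, include the pull-back of $f$ in $F$.

Theorem A retracts $p^{-1}(Z)$ onto the semi-algebraic set $\Sigma_Z=\Sigma\cap|F|^{-1}(W)$. In a suitable triangulation of $\Sigma$, this set is a union of open simplices. It therefore deformation retracts onto a subcomplex of the barycentric subdivision. This proves part 1.

By Hardt's theorem, $|f|:\Sigma_Z\to[0,\infty)$ is trivial over each member of a finite partition into points and open intervals. For $\varepsilon\le\varepsilon'$ in one member, the part of $\Sigma_Z$ over $[\varepsilon,\varepsilon']$ is a product. So both inclusions in part 2 are homotopy equivalences for $\Sigma_Z$. The homotopies relating $Z$, $p^{-1}(Z)$ and $\Sigma_Z$ all preserve $|f|$, and part 2 follows.

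Part 3 follows from the second assertions of Theorem A and Proposition 6.1. ∎

### Proof of Theorem C

A neighbourhood of $x$ contains a neighbourhood $U$ that is a compact analytic domain. Apply Proposition 6.1 to $U$, obtaining $p:Y\to U$ and a section $\sigma$. Let $h$ be a tame retraction of $Y$.

Choose a contractible open neighbourhood $N$ of $h_1\sigma(x)$ in the skeleton. Since $h_1h_u=h_1$, the open set $h_1^{-1}(N)$ is stable under $h$ and retracts onto $N$. So it is contractible. The set $\sigma^{-1}h_1^{-1}(N)$ is a neighbourhood of $x$, and its inclusion in $U$ factors through $h_1^{-1}(N)$. This proves the first assertion.

Now suppose that $x$ has a neighbourhood $Z$ that is a compact analytic domain in a strictly affinoid space $Y$. Let $U\subset Z$ be an open neighbourhood of $x$ in the ambient space. Choose a finite set $F\subset\mathcal O(Y)$, a semi-algebraic set $W\subset\mathbb R^F$ and an open set $O\subset\mathbb R^F$ with
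$$Z=|F|^{-1}(W),\qquad x\in Z\cap|F|^{-1}(O)\subset U.$$

Let $h$ be a tame retraction of $Y$ for $|F|$. The set $\Sigma\cap Z$ is a finite polyhedron. In it, choose a contractible open neighbourhood $N$ of $h_1(x)$ contained in $|F|^{-1}(O)$. Then $h_1^{-1}(N)$ is contractible, contains $x$, lies in $U$, and is open in $Z$. It is therefore open in $U$, and hence in the ambient space. ∎
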